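\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage[left=2.4cm,right=2.6cm,top=2.5cm,bottom=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}

\title[The critical $k$-Hessian equation]{The critical $k$-Hessian equation without symmetry: global compactness and the effect of topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet problem for the $k$-Hessian equation with critical Sobolev exponent on a smooth, bounded, strictly $(k-1)$-convex domain of $\R^N$, where $2\le k<N/2$. We prove that it has a classical $k$-admissible solution whenever the reduced homology of the domain is nontrivial. This is the Bahri--Coron theorem for a fully nonlinear operator. We also prove the Brezis--Nirenberg theorem, previously known for radial functions on a ball, on every strictly $(k-1)$-convex domain. Both results rest on a global compactness theorem of Struwe type.
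\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Let $\Omega\subset\R^N$ be a smooth bounded domain and let $2^*=2N/(N-2)$. The embedding of $H^1_0(\Omega)$ into $L^{2^*}(\Omega)$ is not compact. Three classical theorems describe the consequences for the problem
\[
-\Delta u=u^{2^*-1}+\lambda u,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\]
H. Brezis and L. Nirenberg \cite{BN} found a solution for every positive $\lambda$ below the first eigenvalue when $N\ge4$. M. Struwe \cite{Struwe} showed that compactness is lost only through finitely many bubbles. A. Bahri and J.-M. Coron \cite{BC} proved that the problem with $\lambda=0$, which has no solution in a star-shaped domain, is solvable if $\Omega$ has nontrivial reduced homology with $\Z_2$ coefficients. For related results on the $p$-Laplacian, see \cite{MW,MSS}.

We establish these three theorems for the $k$-Hessian operator $F_k[u]=\sigma_k(D^2u)$, where $\sigma_k$ is the $k$-th elementary symmetric function of the eigenvalues. A function $u\in C^2(\Omega)$ is \emph{$k$-admissible} if $F_j[u]\ge0$ for $1\le j\le k$. We denote by $\Phi_0^k(\Omega)$ the cone of $k$-admissible functions in $C^2(\overline\Omega)$ that vanish on $\partial\Omega$. Throughout the paper
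\[
2\le k<\frac N2,\qquad k^*=\frac{N(k+1)}{N-2k},
\]
and $\Omega$ is a smooth, bounded, connected and \emph{strictly $(k-1)$-convex} open set. The last condition means that the first $k-1$ elementary symmetric functions of the principal curvatures of $\partial\Omega$ are positive. It is the standard hypothesis for the Dirichlet problem \cite{CNS}. X.-J. Wang \cite{Wang} proved the Sobolev inequality
\begin{equation}\label{sob}
\|u\|_{L^{k^*}(\Omega)}^{k+1}\le C\int_\Omega(-u)F_k[u]\ud x,\qquad u\in\Phi^k_0(\Omega),
\end{equation}
with $C=C(N,k)$. He also showed that
\[
\lambda_1=\inf\Big\{\int_\Omega(-u)F_k[u]\ud x\;\Big|\;u\in\Phi^k_0(\Omega),\ \|u\|_{L^{k+1}(\Omega)}=1\Big\}>0
\]
is an eigenvalue: some negative $k$-admissible $\varphi\in C^\infty(\Omega)\cap C^{1,1}(\overline\Omega)$, vanishing on $\partial\Omega$, solves $F_k[\varphi]=\lambda_1|\varphi|^k$. For $\lambda\ge0$ we consider the critical problem
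\begin{equation}\label{P}
\left\{\begin{aligned}
&F_k[u]=(-u)^{k^*-1}+\lambda(-u)^k,\quad u<0&&\text{in }\Omega,\\
&u=0&&\text{on }\partial\Omega .
\end{aligned}\right.
\end{equation}
A \emph{solution} will always be a $k$-admissible function in $C^\infty(\Omega)\cap C^{1,1}(\overline\Omega)$.

K. Tso \cite{Tso} identified the critical exponent and proved nonexistence in star-shaped domains for $\lambda=0$. Below the critical exponent, K.-S. Chou and X.-J. Wang \cite{CW} developed an existence theory in general domains; see \cite{HK} for its weighted version. At or above the critical exponent, the existence results known to us concern radial functions on a ball. Problem \eqref{P} was studied in that class in \cite{CGY,CFM}. J.F. de Oliveira and P. Ubilla \cite{dOU}, extending \cite{dORU}, obtained radial extremals and radial solutions for the exponent $k^*+|x|^\alpha$.

As pointed out in \cite{dOU}, the usual variational methods do not apply directly on the cone $\Phi^k_0(\Omega)$. Radial symmetry avoids this difficulty by reducing the problem to a weighted Sobolev space on an interval. Without symmetry, one has to describe the loss of compactness for an operator that is not uniformly elliptic, and then prove that the weak solutions obtained are smooth.

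Our main result is the following.

\begin{theorem}\label{thm1}
Suppose that $H_j(\Omega;\Z)\ne0$ for some $j\ge1$, and let $\lambda\ge0$. Then \eqref{P} has a solution if and only if $\lambda<\lambda_1$. In particular, the equation $F_k[u]=(-u)^{k^*-1}$ has a negative $k$-admissible solution vanishing on $\partial\Omega$.
\end{theorem}

For example, a thin tubular neighborhood of any closed connected submanifold of dimension between $1$ and $N-k$ satisfies the hypotheses. By Tso's result, the assumption on the homology cannot simply be omitted. To our knowledge, Theorem~\ref{thm1} is the first result of Bahri--Coron type for a fully nonlinear Dirichlet problem.

With no assumption on the topology, we have:

\begin{theorem}\label{thm2}
There is $\lambda_*\in[0,\lambda_1)$ such that \eqref{P} has a solution for every $\lambda\in(\lambda_*,\lambda_1)$. If $N\ge2k(k+1)$, one can take $\lambda_*=0$. There is no solution for $\lambda\ge\lambda_1$.
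\end{theorem}

The bound $2k(k+1)$ is the one found for the ball in \cite{CGY,CFM}, where lower dimensions admit no radial solution for small $\lambda$. Theorem~\ref{thm1} shows that this obstruction disappears in domains with nontrivial homology.

To state the compactness theorem, we introduce the bubbles
\[
U(x)=c_{N,k}(1+|x|^2)^{-\frac{N-2k}{2k}},\qquad U_{y,\epsilon}(x)=\epsilon^{-N/k^*}U\Big(\frac{x-y}{\epsilon}\Big),\qquad \kappa=\int_{\R^N}U^{k^*}\ud x,
\]
where $c_{N,k}>0$ is chosen so that $F_k[-U]=U^{k^*-1}$.

\begin{theorem}\label{thm3}
Let $\lambda\ge0$. Let $(u_j)\subset\Phi^k_0(\Omega)$ be bounded in $L^{k^*}(\Omega)$ and satisfy
\[
F_k[u_j]-|u_j|^{k^*-1}-\lambda|u_j|^k\to0\quad\text{in }L^{k^*/(k^*-1)}(\Omega).
\]
Then, along a subsequence, there exist a function $u_0$, which is either zero or a solution of \eqref{P}, an integer $m\ge0$, points $y^i_j\to y^i\in\overline\Omega$ and scales $\epsilon^i_j\to0$, $1\le i\le m$, such that $y^i_j\in\Omega$, $\dist(y^i_j,\partial\Omega)/\epsilon^i_j\to\infty$ and
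\[
\Big\|u_j-u_0+\sum_{i=1}^mU_{y^i_j,\epsilon^i_j}\Big\|_{L^{k^*}}\to0,\qquad
|u_j|^{k^*}\ud x\rightharpoonup|u_0|^{k^*}\ud x+\kappa\sum_{i=1}^m\delta_{y^i}.
\]
\end{theorem}

W. Dai, J. Fu, C. Gui and G. Qin \cite{DFGQ} recently proved that the bubbles are the only positive entire $C^2$ solutions of the limit equation. The limits that arise in Theorem~\ref{thm3} are not known in advance to be $C^2$, and they may live in a half-space. We prove their regularity and exclude the half-space.

We work with the inverse of $F_k^{1/k}$. This operator is monotone and sublinear between Lebesgue spaces, and its iterates take the place of a gradient flow. The idea is related to the inverse iteration for eigenvalues in \cite{AK,Le}. The topological argument follows the scheme of \cite{BC}. In place of the asymptotic expansion used there, we estimate the interaction of bubbles by a Picone inequality, in the spirit of the convexity argument of \cite{DS}.

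Section~\ref{sec2} constructs the inverse operator. Section~\ref{sec3} treats regularity and the limit problems. Theorems~\ref{thm3}, \ref{thm2} and \ref{thm1} are proved in Sections~\ref{sec4}, \ref{sec5} and \ref{sec6}, respectively.

\section{An auxiliary operator}\label{sec2}

We set
\[
p=k^*,\quad q=\frac p{p-1},\quad r=kq=\frac{N(k+1)}{N+2},\quad \beta=\frac{p-1}k=\frac pr,\quad \gamma=\frac{N-2k}k .
\]
Then $k<r<k+1<p$, $r<N/2$, $\beta>1$, and
\[
\frac1r-\frac1p=\frac{\beta-1}p=\frac2N,\qquad \frac{k+1}r=1+\frac2N .
\]
We write $\|\cdot\|_s$ for the $L^s$ norm and $L^s_+$ for the nonnegative cone. Functions are extended by zero outside their domains. A smooth, bounded, strictly $(k-1)$-convex domain will be called \emph{regular}.

Let $\Gamma_k$ be the convex cone of symmetric matrices on which $\sigma_1,\dots,\sigma_k>0$. The function $\cF=\sigma_k^{1/k}$ is concave and homogeneous of degree one on $\overline\Gamma_k$. Since $k\ge2$, we have $|A|\le\operatorname{tr}A$ on $\overline\Gamma_k$. For $v=-u$, the equation in \eqref{P} reads
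\[
\cF(-D^2v)=\psi(v),\qquad\psi(t)=(t^{p-1}+\lambda t^k)^{1/k}.
\]
The function $\psi$ is increasing and convex, and $0\le\psi(t)-t^\beta\le\lambda^{1/k}t$.

Besides \eqref{sob}, we use three known results.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} \cite{CNS} If $D$ is regular and $0<f\in C^\infty(\overline D)$, there is a unique $z\in C^\infty(\overline D)$ with $-D^2z\in\Gamma_k$, $\cF(-D^2z)=f$ and $z|_{\partial D}=0$.
\item\label{K2} \cite[Theorem 3.1]{Ver} If $z_1,z_2$ correspond in this way to $f_1,f_2$, then
\[
\int f_1^kz_2\le\Big(\int f_1^kz_1\Big)^{\frac k{k+1}}\Big(\int f_2^kz_2\Big)^{\frac1{k+1}}.
\]
\item\label{K3} \cite{Lab,PV} If $z\ge0$ is smooth, $-D^2z\in\Gamma_k$ and $\cF(-D^2z)=f$ in $B_{3R}(x)$, then
\[
cW^{R/8}f(x)\le z(x)\le CW^{2R}f(x)+C\inf_{B_R(x)}z,
\]
where $c,C>0$ depend only on $N$ and $k$, and
\[
W^Rf(x)=\int_0^R\Big(t^{2k-N}\int_{B_t(x)}f^k\Big)^{1/k}\frac{\mathrm dt}t.
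\]
\end{enumerate}

Write $W=W^\infty$; this operator is sublinear. For $s>k$ put
\[
[f]_s=\sup_{x,t}\,t^{N/s}\Big(t^{-N}\int_{B_t(x)}f^k\Big)^{1/k}\le C\|f\|_s .
\]
Let $k<s<N/2$, and let $\mathrm M$ be the maximal operator. Splitting the integral at $t=\rho$, as in \cite{Hed}, gives $Wf\le C\rho^2(\mathrm Mf^k)^{1/k}+C\rho^{2-N/s}[f]_s$. We optimize in $\rho$ and use the maximal theorem to obtain
\begin{equation}\label{W1}
\|Wf\|_{s^*}\le C\|f\|_s^{1-2s/N}[f]_s^{2s/N}\le C\|f\|_s,\qquad \frac1{s^*}=\frac1s-\frac2N .
\end{equation}
Note that $r^*=p$. Splitting at $t=1$ gives
\begin{equation}\label{W2}
\|Wf\|_\infty\le C(\|f\|_r+\|f\|_s),\qquad s>N/2 .
\end{equation}

\subsection{The least supersolution}
Let $\mathcal L$ be the set of symmetric matrices $a$ with $a:A\ge\cF(A)$ for all $A\in\overline\Gamma_k$. Its elements are positive definite. It contains $D\cF(A)$ for each $A\in\Gamma_k$, and it is stable under addition of elements of the dual cone of $\overline\Gamma_k$. Hence, for $t\ge0$, the inequality $a:A\ge t$ holds for all $a\in\mathcal L$ exactly when $A\in\overline\Gamma_k$ and $\cF(A)\ge t$.

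For an open set $D$ and $f\in L^r_+(D)$, define
\[
\cP_D(f)=\{w\in L^1_{\rm loc}(D)\;|\;w\ge0,\ -a:D^2w\ge f\text{ in }\mathcal D'(D)\text{ for all }a\in\mathcal L\}.
\]
The elements of $\cP_D(f)$ are superharmonic, and their mollifications have $-D^2w\in\overline\Gamma_k$. In particular $|D^2w|\le-\Delta w$ as measures. The class $\cP_D(f)$ is closed in $L^1_{\rm loc}$. It is also closed under the minimum of two functions, because this is true for each linear operator $a:D^2$. Clearly $\cP_D(f)+\cP_D(h)\subset\cP_D(f+h)$.

\begin{lemma}\label{lemS}
The class $\cP_D(f)$ has a least element $S_Df$, with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item $S_Df$ is nondecreasing in $f$ and in $D$, and sublinear in $f$. Moreover $|S_Df-S_Dh|\le S_D|f-h|$ and $S_Df\le CWf$, with $C=C(N,k)$.
\item If $\tau$ is a similarity of ratio $\rho$, then $(S_Df)\circ\tau=S_{\tau^{-1}D}(\rho^2f\circ\tau)$.
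\item Let $O\subset D$ be open and $w\in\cP_O(f)$. If $w\ge S_Df$ near each point of $D\cap\partial O$, then $w\ge S_Df$ in $O$.
\item Let $D$ be bounded and $f\in C(\overline D)$. If $z\in C^2(D)\cap C(\overline D)$ satisfies $-D^2z\in\overline\Gamma_k$, $\cF(-D^2z)=f$ and $z|_{\partial D}=0$, then $z=S_Df$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $0\le f\in C_c^\infty(\R^N)$. Let $z_R$ be the solution in \ref{K1} on $B_{4R}$ with right-hand side $f+R^{-N}$. By \eqref{sob} and H\"older's inequality, $\|z_R\|_p$ is bounded as $R\to\infty$. By \ref{K3},
\[
z_R\le CWf+CR^{2-N}+CR^{-N/p}\quad\text{in }B_R.
\]
Bounded families of superharmonic functions are precompact in $L^1_{\rm loc}$, so we obtain $w_0\in\cP_{\R^N}(f)$ with $w_0\le CWf$. Approximation and \eqref{W1} give such a $w_0$ for every $f\in L^r_+$.

Now choose a decreasing sequence in $\cP_D(f)$, below $w_0$, that minimizes $\int_Dw^p$. Its limit is the least element. Properties (a) and (b) follow from minimality. For (c), the function equal to $\min(w,S_Df)$ in $O$ and to $S_Df$ elsewhere belongs to $\cP_D(f)$.

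For (d), take $w\in\cP_D(f)$. Its mollification $w_\eta$ at scale $\eta$ satisfies $\cF(-D^2w_\eta)\ge f-o(1)$ on the set $\{\dist(\cdot,\partial D)>2\eta\}$, and $z\le o(1)$ on the boundary of this set. Fix a ball $B_R\supset\overline D$. The classical comparison principle gives $z\le w_\eta+o(1)(R^2-|x|^2)$. Hence $z\le w$.
\end{proof}

Thus \eqref{W1} and \eqref{W2} hold for $S_D$, and $S_D:L^r_+\to L^p_+$ is Lipschitz, uniformly in $D$. We write $S=S_\Omega$ and
\[
\cE_D(f)=\int_Df^kS_Df\ud x,\qquad \cE=\cE_\Omega.
\]
By density, on a regular domain \ref{K2} extends to
\begin{equation}\label{schwarz}
\int_Df^kS_Dh\le\cE_D(f)^{\frac k{k+1}}\cE_D(h)^{\frac1{k+1}},\qquad f,h\in L^r_+(D).
\end{equation}

\subsection{Three properties of the operator}
The first is a Picone inequality. It is related to the spectral characterization of $\lambda_1$ in \cite{Le}.

\begin{lemma}\label{picone}
Let $D$ be regular, $f,h\in L^r_+(D)$ and $0<w\in\cP_D(f)$. Then
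\[
\int_D\frac{f^k}{w^k}(S_Dh)^{k+1}\ud x\le\cE_D(h).
\]
\end{lemma}

\begin{proof}
By monotone convergence, we may assume that $h$ is bounded and that $\inf w>0$. Put $\omega=f/w$, $h_0=h$, $\phi_j=S_Dh_j$ and $h_{j+1}=\omega\phi_j$. Define
\[
n_j^{k+1}=\int\omega^k\phi_j^{k+1},\qquad e_j^{k+1}=\cE_D(h_j).
\]
We have $\phi_0\le Cw$ and $S_D(\omega w)\le w$. By induction, $\phi_j\le Cw$ and $\phi_{j+1}\le CS_Df$, with the same $C$ for all $j$. Therefore $(n_j)$ is bounded. By \eqref{schwarz} and H\"older's inequality,
\[
n_j^{k+1}=\int h_{j+1}^k\phi_j\le e_{j+1}^ke_j,\qquad e_{j+1}^{k+1}=\int\omega^k\phi_j^k\phi_{j+1}\le n_j^kn_{j+1}.
\]
Suppose that $n_j\ge\theta e_j>0$ with $\theta>1$. The first inequality gives $e_{j+1}^k\ge\theta n_j^k$, and the second then gives $n_{j+1}\ge\theta e_{j+1}\ge\theta n_j$. So $n_0>e_0$ would force $n_j\to\infty$. Hence $n_0\le e_0$.
\end{proof}

\begin{lemma}\label{lower}
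For each compact $K\subset\Omega$ there is $c>0$ such that $Sf\ge c(\int_Kf^k)^{1/k}$ on $K$ for all $f\in L^r_+(\Omega)$.
\end{lemma}

\begin{proof}
We may assume that $f$ is smooth and positive. Cover $K$ by finitely many balls $B_\rho(y_i)$ with $B_{100\rho}(y_i)\subset\Omega$. One of them carries a fixed fraction of $\int_Kf^k$. On this ball the required bound follows from \ref{K3} with $R=32\rho$. Since $Sf$ is superharmonic and $\Omega$ is connected, comparison with the capacitary potential of the ball extends the bound to $K$.
\end{proof}

We write $D_j\to D$ if, for large $j$, $D_j$ contains any given compact subset of $D$ and misses any given compact subset of $\R^N\setminus\overline D$.

\begin{lemma}\label{domains}
Let $D_j\to D$, where $D$ is $\R^N$ or a half-space. Then $S_{D_j}f\to S_Df$ in $L^p(\R^N)$ for every $f\in L^r_+(\R^N)$.
\end{lemma}

\begin{proof}
We may assume that $f$ is bounded and compactly supported. All the functions involved are dominated by $S_{\R^N}f$, which lies in $L^p$ and tends to zero at infinity. Every $L^1_{\rm loc}(D)$ limit point of $S_{D_j}f$ belongs to $\cP_D(f)$, so it is at least $S_Df$. This settles the case $D=\R^N$.

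Let $D=\R^N_+=\{x_N>0\}$ and $D^\eta=\{x_N>-\eta\}$. Choose $R$ with $S_{\R^N}f\le\eta$ for $|x|\ge R-1$. For large $j$ we have $D_j\cap B_R\subset D^\eta$, and Lemma~\ref{lemS}(c) gives $S_{D_j}f\le\eta+S_{D^\eta}f$. By Lemma~\ref{lemS}(b) and the continuity of translations, $S_{D^\eta}f\to S_Df$ in $L^p$ as $\eta\to0$. The claim follows by dominated convergence.
\end{proof}

\section{Regularity and the limit problems}\label{sec3}

In this section either $D=\Omega$ and $\lambda\ge0$, or $D\in\{\R^N,\R^N_+\}$ and $\lambda=0$.

\begin{proposition}\label{reg}
Let $0\not\equiv v\in L^p_+(D)$ satisfy $v=S_D\psi(v)$. Then $v$ is positive and smooth in $D$, with $-D^2v\in\Gamma_k$ and $\cF(-D^2v)=\psi(v)$. It tends to zero at $\partial D$ and at infinity. If $D=\Omega$, then $v\in C^{1,1}(\overline\Omega)$, so that $-v$ is a solution of \eqref{P}.
\end{proposition}

We divide the proof into four parts.

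\subsection{Boundedness and continuity}
The function $v$ is positive because it is superharmonic. For boundedness we argue as in \cite{BK}. The quotient $\omega=\psi(v)/v$ belongs to $L^{N/2}(D)$. Suppose that $v\in L^t$ for some $t\ge p$, and let $t<t_1<\infty$ with $1/t_1\ge1/t-2/N$. Write $\omega=\omega_1+\omega_2$, where both terms are nonnegative, $\|\omega_1\|_{N/2}$ is small, and $\omega_2$ is bounded with bounded support. By \eqref{W1}, the function $b=S_D(\omega_2v)$ lies in $L^p\cap L^{t_1}$, and the sublinear operator $Aw=S_D(\omega_1w)$ has norm at most $1/2$ for both the $L^p$ and the $L^{t_1}$ norms. Iterating $v\le b+Av$, we get $v\le\sum_{j\ge0}A^jb\in L^{t_1}$. Hence $v\in L^t$ for all $p\le t<\infty$, and $v$ is bounded by \eqref{W2}.

If $D=\Omega$, approximate $\psi(v)$ in $L^N$ by uniformly bounded smooth positive functions. By \eqref{W2}, $v$ is a uniform limit of the corresponding solutions in \ref{K1}. So $v\in C(\overline\Omega)$ and $v|_{\partial\Omega}=0$.

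If $D$ is unbounded, the group of maps $\tau(x)=\rho x+b$ that preserve $D$ acts transitively on $D$. Each $\tau\cdot v=\rho^{N/p}v\circ\tau$ solves the same equation as $v$. By \eqref{W2}, $\|\tau\cdot v-v\|_\infty\to0$ as $\tau$ tends to the identity. Hence $v$ is continuous. Approximating $v^\beta$ in $L^r\cap L^N$ by bounded compactly supported functions, we see that $v\le CW(v^\beta)\to0$ at infinity.

Finally let $D=\R^N_+$ and $\eta>0$. Choose $R$ with $v\le\eta$ for $|x|\ge R-1$. For large $b$, the concave function
\[
w=\eta+\eta R^{-2}(R^2-|x'|^2)+bx_N(R-x_N)
\]
belongs to $\cP_{D\cap B_R}(v^\beta)$. Lemma~\ref{lemS}(c) gives $v\le w$ in $D\cap B_R$. Therefore $v\to0$ as $x_N\to0$.

\subsection{Second derivatives in the unbounded case}
We claim that there are a compact set $K\subset D$ and a constant $C$, depending on $v$, such that
\begin{equation}\label{locmax}
w\in L^p_+\cap L^\infty,\quad w\le\beta S_D(v^{\beta-1}w)\quad\Longrightarrow\quad\|w\|_\infty\le C\|w\|_{L^1(K)}.
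\end{equation}
Choose $K$ so that $\|v^{\beta-1}\|_{L^{N/2}(D\setminus K)}$ is small. Then \eqref{W1} gives $\|w\|_p\le C\|w\|_{L^r(K)}$. For a finite $s>\max(p,N/2)$, \eqref{W2} gives
\[
\|w\|_\infty\le C\|w\|_p+C\|w\|_p^{p/s}\|w\|_\infty^{1-p/s}.
\]
Thus $\|w\|_\infty\le C\|w\|_{L^r(K)}\le C\|w\|_\infty^{1-1/r}\|w\|_{L^1(K)}^{1/r}$, which proves \eqref{locmax}.

Let $(\tau_h)$ be a one-parameter group of translations or dilations preserving $D$. Let $Z$ be the generator of $v\mapsto\tau_h\cdot v$. Take
\[
\bar v=\tau_h\cdot v\qquad\text{or}\qquad\bar v=\tfrac12(\tau_h\cdot v+\tau_{-h}\cdot v).
\]
By the convexity of $t^\beta$, we have $\bar v\in\cP_D(\bar v^\beta)$. Minimality then gives
\[
w:=(v-\bar v)^+\le S_D\big((v^\beta-\bar v^\beta)^+\big)\le\beta S_D(v^{\beta-1}w).
\]
Since $\nabla v\in L^1_{\rm loc}$ and $D^2v$ is a Radon measure, $\|w\|_{L^1(K)}$ is $O(|h|)$ in the first case and $O(h^2)$ in the second. Letting $h\to0$ in \eqref{locmax}, we obtain $|Zv|\le C$ and $-Z^2v\le C$ in $\mathcal D'(D)$.

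For $D=\R^N$, translations give $|D^2v|\le-\Delta v\le C$. For $D=\R^N_+$, consider a point $x^0$, which we may take to be $(0,t)$. We use $Z=\partial_1,\dots,\partial_{N-1}$ and $Z=x\cdot\nabla+N/p$. The first-order bounds show that $v$ is Lipschitz near $x^0$. The second-order bounds then give
\[
-\sum_{i<N}v_{ii}-t^{-2}\sum_{i,j}x_ix_jv_{ij}\le C\quad\text{near }x^0.
\]
The coefficient matrix is the identity at $x^0$, and $|D^2v|\le-\Delta v$. So the left-hand side is at least $-\frac12\Delta v$ near $x^0$. Hence $v\in C^{1,1}_{\rm loc}(D)$.

\subsection{Second derivatives in $\Omega$}
We begin with a priori estimates. Let $0<f\in C^\infty(\overline\Omega)$, $z=Sf$, $a=D\cF(-D^2z)$ and $L=-a:D^2$. For smooth positive $h$ we have $L(Sh)\ge h$. The maximum principle and \eqref{W2} therefore give
\[
w\le\max_{\partial\Omega}w+C\|(Lw)^+\|_N,\qquad w\in C^2(\overline\Omega).
\]
Differentiating the equation, we get $Lz_i=f_i$ and, by concavity, $L(-\Delta z)\le-\Delta f$. Also $0\le z\le\|f\|_\infty S1$, which bounds $|\nabla z|$ on $\partial\Omega$. Since $-\Delta z\ge0$, it follows that
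\begin{equation}\label{est1}
\|\nabla z\|_\infty\le C\|f\|_\infty+C\|\nabla f\|_N,\qquad\|\Delta z\|_1+\|\nabla z\|_2\le C\|f\|_\infty .
\end{equation}
If in addition $\|f\|_{C^1}\le M$ and $f\ge1/M$ on a fixed ball in $\Omega$, we claim that
\begin{equation}\label{est2}
\|\Delta z\|_\infty\le C_M+C\|(-\Delta f)^+\|_N .
\end{equation}

It suffices to bound $D^2z$ on $\partial\Omega$, which we do as in \cite{CNS}. By Hopf's lemma and \eqref{est1}, $c_M\le|\nabla z|\le C_M$ on $\partial\Omega$. The tangential block of $-D^2z$ is $|\nabla z|$ times the second fundamental form. So this block is bounded, and its $\sigma_{k-1}$ is bounded below by a positive constant.

Place a boundary point at the origin, with inner normal $e_N$ and principal curvatures $\kappa_i$ in the directions $e_i$. The Killing field $Y=\partial_i+\kappa_i(x_i\partial_N-x_N\partial_i)$ satisfies $LYz=Yf$ in $\Omega$ and $|Yz|\le C_M|x|^2$ on $\partial\Omega$. Since $-D^2(S1)$ ranges in a compact subset of $\Gamma_k$, we have $L(S1)\ge c(1+\operatorname{tr}a)$. Hence $|Yz|\le C'_MS1+C_M|x|^2$ in $\Omega$, which bounds $z_{iN}(0)$. The equation now bounds $z_{NN}(0)$, and \eqref{est2} follows.

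We apply these estimates along an iteration. By \eqref{est1} and the approximation used above, $v\in H^1_0(\Omega)$. Let $z_0$ be the mollification of $v$ at a small scale $\eta$. Then
\[
\|z_0-v\|_N\le C\eta^{2/N},\qquad\|z_0\|_{C^2}\le C\eta^{-2},\qquad\|\nabla z_0\|_2\le C,
\]
and $z_0\to v$ uniformly as $\eta\to0$. Put
\[
z_{i+1}=S\psi(z_i+\eta),\qquad J=\lceil|\log\eta|^{1/2}\rceil .
\]
By \eqref{W2} and induction, $\|z_i-v\|_\infty\le C^i\eta^{2/N}$ for $1\le i\le J$. This bound tends to zero uniformly in $i\le J$.

Let $a_i=1+\|\nabla z_i\|_\infty$. By \eqref{est1} and interpolation between $L^2$ and $L^\infty$, we have $a_{i+1}\le Ca_i^{1-2/N}$. Therefore
\[
\log a_J\le C+(1-2/N)^J\log a_0\le C .
\]
Letting $\eta\to0$, we find that $v$ is Lipschitz. Consequently $a_0\le C$, and then $a_i\le C$ for all $i\le J$.

Now \eqref{est2} applies to $f=\psi(z_i+\eta)$, with $M$ independent of $i$ and $\eta$. By the convexity of $\psi$, we have $(-\Delta f)^+\le C|\Delta z_i|$. Let $b_i=1+\|\Delta z_i\|_\infty$. Then $b_1\le C\eta^{-2}$. For $i\ge1$, interpolation with the $L^1$ bound in \eqref{est1} gives $b_{i+1}\le Cb_i^{1-1/N}$. As before, $b_J\le C$. Since $|D^2z_J|\le-\Delta z_J$, we conclude that $v\in C^{1,1}(\overline\Omega)$.

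\subsection{Smoothness}
In all cases $v\in C^{1,1}_{\rm loc}(D)$. At almost every point $x^0$ it has a second-order Taylor polynomial $P$, with $-D^2P\in\Gamma_k$ and $\cF(-D^2P)\ge\psi(v(x^0))$. Suppose that the inequality is strict. For small $\eta$, then small $\rho$, the function $P+\eta|x-x^0|^2-\eta\rho^2/2$ belongs to $\cP_{B_\rho(x^0)}(\psi(v))$. It exceeds $v$ near $\partial B_\rho(x^0)$ but not at $x^0$, contrary to Lemma~\ref{lemS}(c). Thus the equation holds almost everywhere.

Locally, $-D^2v$ takes its values in a compact set $\mathcal K\subset\Gamma_k$. On $\mathcal K$, the function $\cF$ agrees with the concave, uniformly elliptic operator $A\mapsto\min_{B\in\mathcal K}D\cF(B):A$. A $W^{2,\infty}$ solution is a viscosity solution. The Evans--Krylov and Caffarelli estimates \cite[Theorems 6.6 and 8.1]{CC}, followed by Schauder theory, give $v\in C^\infty(D)$. This proves Proposition~\ref{reg}.\qed

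\subsection{The limit problems}
For $D=\R^N$, the next result follows from Proposition~\ref{reg} and \cite{DFGQ}. The integral form of the moving plane method \cite{CLO} treats both cases at once.

\begin{proposition}\label{liouville}
Let $D\in\{\R^N,\R^N_+\}$, and let $0\not\equiv v\in L^p_+(D)$ satisfy $v=S_D(v^\beta)$. Then $D=\R^N$ and $v=U_{y,\epsilon}$ for some $y$ and $\epsilon$.
\end{proposition}

\begin{proof}
Let $e$ be a unit vector, with $e=e_N$ if $D=\R^N_+$. Put $\Sigma_\mu=\{x\in D\,|\,x\cdot e<\mu\}$. Let $v_\mu$ be the reflection of $v$ in the plane $x\cdot e=\mu$, and let $w_\mu=(v-v_\mu)^+\mathbf 1_{\Sigma_\mu}$. For $\eta>0$, the function $v_\mu+\eta+\beta S_D(v^{\beta-1}w_\mu)$ belongs to $\cP_{\Sigma_\mu}(v^\beta)$ and exceeds $v$ near the plane. By Lemma~\ref{lemS}(c), $w_\mu\le\beta S_D(v^{\beta-1}w_\mu)$. Hence
\[
\|w_\mu\|_p\le C\Big(\int_{\{w_\mu>0\}}v^p\Big)^{2/N}\|w_\mu\|_p .
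\]
So $w_\mu=0$ whenever the integral is small. This is the case for $\mu$ near the lower end of its range.

Let $\mu_0$ be the largest number such that $w_\mu=0$ for all $\mu\le\mu_0$. It is finite, since $v$ is positive and tends to zero at infinity. By the concavity of $\cF$, the function $v_{\mu_0}-v\ge0$ is a supersolution of the locally uniformly elliptic operator $-D\cF(-D^2v):D^2$ in $\Sigma_{\mu_0}$. Thus it is either positive or identically zero. If it were positive, the integral above would tend to zero as $\mu\downarrow\mu_0$, contradicting the choice of $\mu_0$. Therefore $v=v_{\mu_0}$ in $\Sigma_{\mu_0}$.

In $\R^N_+$ this is impossible, because $v$ vanishes on $\{x_N=0\}$ and is positive on $\{x_N=2\mu_0\}$. In $\R^N$, the function $v$ has a plane of symmetry in every direction and decays at infinity, so it is radial about some point $y$. The radial equation can be written as
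\[
v(\rho)=v(0)-\int_0^\rho\Big(c\,s^{k-N}\int_0^st^{N-1}v(t)^{\beta k}\ud t\Big)^{1/k}\ud s,\qquad c=N\Big/\binom Nk .
\]
By Minkowski's and Gronwall's inequalities, $v(0)$ determines the solution. Hence $v=U_{y,\epsilon}$.
\end{proof}

\section{Global compactness: Proof of Theorem~\ref{thm3}}\label{sec4}

\begin{lemma}\label{split}
Suppose either that $D_j=D=\Omega$ and $\lambda\ge0$, or that $\lambda=0$ and $D_j\to D$, where $D$ is $\R^N$ or a half-space. Let $f_j\in L^r_+(D_j)$ be bounded, put $v_j=S_{D_j}f_j$, and assume that $\|f_j-\psi(v_j)\|_r\to0$. Then, along a subsequence, $f_j\to f=\psi(v)$ almost everywhere, where $v\in L^p_+(D)$ solves $v=S_D\psi(v)$. Moreover, $h_j=(f_j-f)^+$ and $s_j=S_{D_j}h_j$ satisfy
\[
\|v_j-v-s_j\|_p+\|v_j^p-v^p-s_j^p\|_1+\|h_j-s_j^\beta\|_r\to0 .
\]
\end{lemma}

\begin{proof}
The functions $v_j$ are superharmonic in $D_j$ and bounded in $L^p$. Along a subsequence, $v_j\to v$ and $f_j\to f=\psi(v)$ almost everywhere. By dominated convergence, $f_j=f+h_j+o(1)$ in $L^r$.

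Next, $S_{\R^N}h_j\to0$ in $L^1_{\rm loc}$. Indeed, $h_j\mathbf 1_{B_R}\to0$ in $L^s$ for $k<s<r$, so \eqref{W1} applies to this part. For the other part, $W(h_j\mathbf 1_{\R^N\setminus B_R})\le CR^{-N/p}$ on $B_{R/2}$. We may therefore assume that $S_{\R^N}h_j\to0$, and hence $s_j\to0$, almost everywhere.

Monotonicity and subadditivity give
\[
0\le S_{D_j}f+s_j-S_{D_j}(f+h_j)\le\min(S_{\R^N}f,S_{\R^N}h_j).
\]
The right-hand side tends to zero in $L^p$ by dominated convergence. Together with Lemma~\ref{domains}, this shows that $v_j=S_Df+s_j+o(1)$ in $L^p$. In particular $v=S_Df$.

The remaining statements follow by the argument of Brezis and Lieb \cite{BL}. It gives $\|v_j^p-v^p-s_j^p\|_1\to0$ directly. For $a,b\ge0$ and $\eta>0$ we also have
\[
|\psi(a+b)-\psi(a)-b^\beta|\le\eta b^\beta+C_\eta(a^\beta+\lambda).
\]
So the same argument gives $\psi(v_j)=\psi(v)+s_j^\beta+o(1)$ in $L^r$. Hence $h_j=s_j^\beta+o(1)$ in $L^r$.
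\end{proof}

\begin{proposition}\label{struwe}
Let $(f_j)$ be bounded in $L^r_+(\Omega)$, with $\|f_j-\psi(Sf_j)\|_r\to0$. Then the conclusions of Theorem~\ref{thm3} hold for $u_j=-Sf_j$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{split} in $\Omega$, and set $u_0=-v$. By Proposition~\ref{reg}, $u_0$ is zero or a solution of \eqref{P}. The remainder $h_j$ is bounded in $L^r$ and satisfies
\begin{equation}\label{rem}
\|h_j\|_k\to0,\qquad\|h_j-(Sh_j)^\beta\|_r\to0 .
\end{equation}
If $\|Sh_j\|_p\to0$, we are done.

Otherwise, \eqref{W1} gives $[h_j]_r\ge c>0$ along a subsequence. So there are $y_j\in\Omega$ and $\epsilon_j>0$ such that $\tilde h_j=\epsilon_j^{N/r}h_j(y_j+\epsilon_j\,\cdot)$ satisfies $\int_{B_1}\tilde h_j^k\ge c'>0$. Since $k<r$ and $\|h_j\|_k\to0$, we have $\epsilon_j\to0$. Along a subsequence, the domains $(\Omega-y_j)/\epsilon_j$ converge to $\R^N$ or to a half-space.

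We apply Lemma~\ref{split} to $\tilde h_j$, with $\lambda=0$. The limit is not zero, because $\tilde h_j$ converges in $L^k_{\rm loc}$. By Proposition~\ref{liouville}, the limit domain is $\R^N$ and the limit solution is a bubble. Thus $\dist(y_j,\partial\Omega)/\epsilon_j\to\infty$. After adjusting $y_j$ and $\epsilon_j$ and scaling back, we obtain $0\le h_j'\le h_j$, again satisfying \eqref{rem}, with
\[
\|Sh_j-U_{y_j,\epsilon_j}-Sh_j'\|_p+\|(Sh_j)^p-U_{y_j,\epsilon_j}^p-(Sh'_j)^p\|_1\to0 .
\]
Each such step lowers $\lim\|Sh_j\|_p^p$ by $\kappa$. The process therefore stops after finitely many steps.
\end{proof}

Theorem~\ref{thm3} is the case $f_j=F_k[u_j]^{1/k}$. Indeed, $u_j=-Sf_j$ by Lemma~\ref{lemS}(d), and $|a^{1/k}-b^{1/k}|\le|a-b|^{1/k}$ for $a,b\ge0$.\qed

\section{An auxiliary extremal problem: Proof of Theorem~\ref{thm2}}\label{sec5}

Suppose first that $u=-v$ solves \eqref{P}. Lemma~\ref{picone}, with $w=v$, $f=\psi(v)$ and $h=\lambda_1^{1/k}|\varphi|$, gives
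\[
\int_\Omega(\lambda+v^{p-1-k})|\varphi|^{k+1}\le\lambda_1\int_\Omega|\varphi|^{k+1}.
\]
Hence $\lambda<\lambda_1$. From now on we assume that $0\le\lambda<\lambda_1$.

\subsection{The functional and its iteration map}
For $w\in L^{k+1}_+(\Omega)$ we have
\[
\lambda_1\|Sw\|_{k+1}^{k+1}\le\cE(w)\le\|w\|_{k+1}^k\|Sw\|_{k+1},
\]
so $\|Sw\|_{k+1}\le\lambda_1^{-1/k}\|w\|_{k+1}$. Moreover,
\[
\big|(\lambda v^k+g)^{1/k}-(\lambda\tilde v^k+\tilde g)^{1/k}\big|\le\lambda^{1/k}|v-\tilde v|+|g-\tilde g|^{1/k}.
\]
By the contraction principle, for each $g\in L^q_+(\Omega)$ the equation
\[
v=S\big((\lambda v^k+g)^{1/k}\big)
\]
has a unique solution $v=Gg$ in $L^{k+1}_+(\Omega)$. The map $G$ is homogeneous of degree $1/k$. It satisfies $Gg\ge S(g^{1/k})$ and $\|Gg-G\tilde g\|_p\le C\|g-\tilde g\|_q^{1/k}$. We define
\[
X=\{g\in L^q_+(\Omega)\;|\;\|g\|_q=1\},\qquad E(g)=\int_\Omega g\,Gg\ud x,\qquad Q=\kappa^{2/N}E .
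\]
The functional $Q$ is positive, bounded and continuous on $X$.

Let $g\in X$ and $h\in L^r_+(\Omega)$. Lemma~\ref{picone} with $w=Gg$ gives
\[
\int g(Gg)^{-k}(Sh)^{k+1}\le\cE(h)-\lambda\|Sh\|_{k+1}^{k+1}.
\]
By H\"older's inequality,
\begin{equation}\label{dual}
\int g\,Sh\le E(g)^{\frac k{k+1}}\big(\cE(h)-\lambda\|Sh\|_{k+1}^{k+1}\big)^{\frac1{k+1}} .
\end{equation}
For $h=(\lambda(G\tilde g)^k+\tilde g)^{1/k}$, this becomes
\begin{equation}\label{dual2}
\int g\,G\tilde g\le E(g)^{\frac k{k+1}}E(\tilde g)^{\frac1{k+1}} .
\end{equation}

For $g\in X$ and $0\le s\le1$, set
\[
Tg=\Big(\frac{Gg}{\|Gg\|_p}\Big)^{p-1},\qquad T_sg=\frac{(1-s)g+sTg}{\|(1-s)g+sTg\|_q},\qquad\delta(g)=\frac{\|Gg\|_p}{E(g)}-1\ge0 .
\]
Then $(T_s)$ is a continuous homotopy in $X$ from the identity to $T$, and $\|T_sg-g\|_q\le2s\|Tg-g\|_q$. The denominator of $T_sg$ is at most one, so $\int T_sg\,Gg\ge E(g)(1+s\delta(g))$. By \eqref{dual2},
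\begin{equation}\label{ascent}
Q(T_sg)\ge(1+s\delta(g))\,Q(g).
\end{equation}
Testing against $Gg/\|Gg\|_p$ shows that $\|g+Tg\|_q\ge1+(1+\delta(g))^{-1}$. By the uniform convexity of $L^q$,
\begin{equation}\label{uc}
\delta(g_j)\to0\quad\Longrightarrow\quad\|Tg_j-g_j\|_q\to0 .
\end{equation}

We give the probability measures on $\overline\Omega$ the Kantorovich--Rubinstein distance $\mathbf d$. It comes from a norm and metrizes weak convergence. We identify the $m$-fold symmetric product of $\overline\Omega$ with
\[
SP^m=\Big\{\frac1m\sum_{i=1}^m\delta_{x_i}\;\Big|\;x_i\in\overline\Omega\Big\},
\]
and we put $b_m=m^{-2/N}$.

\begin{lemma}\label{levels}
Suppose that \eqref{P} has no solution. Let $g_j\in X$ satisfy $\delta(g_j)\to0$ and $Q(g_j)\to b>0$. Then $b=b_m$ for some $m\ge1$, and $\mathbf d(g_j^q\ud x,SP^m)\to0$. In particular, $Q\le1$ on $X$.
\end{lemma}

\begin{proof}
Let $e=\lim E(g_j)=\lim\|Gg_j\|_p$, and choose $\theta>0$ with $(\theta e)^{p-1}=\theta^k$. Put $v_j=\theta Gg_j$ and $f_j=(\lambda v_j^k+\theta^kg_j)^{1/k}$, so that $v_j=Sf_j$. By \eqref{uc}, $v_j^{p-1}=\theta^kg_j+o(1)$ in $L^q$. Hence $\|f_j-\psi(v_j)\|_r\to0$.

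Proposition~\ref{struwe} applies to every subsequence, and $u_0=0$. It gives $(\theta e)^p=m\kappa$ for some $m\ge1$. Since $e^{-k}=(\theta e)^{p-1-k}$, we get $e=(m\kappa)^{-2/N}$, that is, $b=b_m$. Also $g_j^q=v_j^p/(m\kappa)+o(1)$ in $L^1$, which gives the convergence of the measures. Finally, \eqref{ascent} shows that $\delta\to0$ along any maximizing sequence for $Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
By Lemma~\ref{levels}, it suffices to find $g\in X$ with $Q(g)>1$. Taking $h=g^{1/k}$ in \eqref{dual}, we have
\begin{equation}\label{gain}
E(g)^k\ge\cE(h)^k\Big(1-\frac{\lambda\|Sh\|_{k+1}^{k+1}}{\cE(h)}\Big)^{-1}.
\end{equation}
If $h$ is a multiple of $|\varphi|$, the last factor equals $(1-\lambda/\lambda_1)^{-1}$. So $Q(g)>1$ for $\lambda$ close to $\lambda_1$.

Now fix a ball $B=B_\varrho(y)\Subset\Omega$, and define
\[
g_{y,\epsilon}=\kappa_\epsilon^{-1/q}U_{y,\epsilon}^{p-1}\mathbf 1_B\in X,\qquad\kappa_\epsilon=\int_BU_{y,\epsilon}^p .
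\]
Then $\kappa_\epsilon\uparrow\kappa$ as $\epsilon\to0$. By Lemma~\ref{lemS}(d),
\[
S_B(g_{y,\epsilon}^{1/k})=\kappa_\epsilon^{-1/r}\big(U_{y,\epsilon}-U_{y,\epsilon}|_{\partial B}\big).
\]
We have $U_{y,\epsilon}|_{\partial B}\le C\epsilon^{\gamma-N/p}$, and $\int_BU_{y,\epsilon}^{p-1}$ is comparable to $\epsilon^{N/p}$. Consequently, for small $\epsilon$,
\begin{equation}\label{onebubble}
\kappa^{2/N}\cE_B(g_{y,\epsilon}^{1/k})\ge1-C\epsilon^\gamma,\qquad\int g_{y,\epsilon}\ge c\,\epsilon^{N/p},
\end{equation}
with constants depending only on $N$, $k$ and $\varrho$. For $h=g_{y,\epsilon}^{1/k}$ we also have $\cE_B(h)\le\cE(h)\le C$ and
\[
\|Sh\|_{k+1}^{k+1}\ge c\int_{B_{\varrho/2}(y)}U_{y,\epsilon}^{k+1}\ge
\begin{cases}c\,\epsilon^{2k}&\text{if }N>2k(k+1),\\ c\,\epsilon^{2k}|\log\epsilon|&\text{if }N=2k(k+1).\end{cases}
\]
In the first case $\gamma>2k$, and in the second $\gamma=2k$. Thus $\epsilon^{-\gamma}\|Sh\|_{k+1}^{k+1}\to\infty$. If $\lambda>0$, then \eqref{gain} and \eqref{onebubble} give $Q(g_{y,\epsilon})>1$ for small $\epsilon$.\qed

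\section{The effect of topology: Proof of Theorem~\ref{thm1}}\label{sec6}

We have seen that $\lambda<\lambda_1$ is necessary. Let $0\le\lambda<\lambda_1$, and assume for a contradiction that \eqref{P} has no solution.

There are a prime $\ell$ and an integer $d\ge1$ such that $H_d(\Omega;\Z_\ell)\ne0$ and either $\ell=2$ or $d$ is odd. Indeed, a free summand or $2$-torsion in $H_j(\Omega;\Z)$ is detected by $\Z_2$. Torsion of odd prime order $\ell$ gives nonzero $\Z_\ell$-homology in both degrees $j$ and $j+1$. From now on all coefficients are in $\Z_\ell$.

Take a compact polyhedron in $\Omega$ that is a deformation retract of $\overline\Omega$, and let $V$ be its $d$-skeleton. There are $z\in H_d(V)$ and $\alpha\in H^d(\overline\Omega)$ with $\langle\alpha,z\rangle=1$. Fix $\varrho>0$ such that $K=\{\dist(\cdot,V)\le\varrho\}$ lies in $\Omega$.

Let $\Delta_m=\{t\in[0,1]^m\,|\,\sum t_i=1\}$. The symmetric group $\mathfrak S_m$ acts on $V^m\times\Delta_m$ by permuting the pairs $(x_i,t_i)$. We set
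\[
Y_m=(V^m\times\Delta_m)/\mathfrak S_m,\qquad n_m=\dim Y_m=md+m-1 .
\]
Let $Y_m'$ and $Y''_m$ be the subsets where at least one, respectively at least two, of the weights $t_i$ vanish. With the functions $g_{x_i,\epsilon}$ of Section~\ref{sec5}, we define a continuous map
\[
\Theta_m:Y_m\to X,\qquad\Theta_m(x,t)=\Big(\sum_{i=1}^mt_i\,g_{x_i,\epsilon}^q\Big)^{1/q}.
\]
Finally, let $A_m=\{g\in X\,|\,Q(g)>b_{m+1}\}$. These open sets increase with $m$, and $A_0=\emptyset$ by Lemma~\ref{levels}.

We will define classes $z_m\in H_{n_m}(Y_m,Y'_m)$ and prove the following three steps.

\medskip
\noindent\textbf{Step 1:} There is $m_0$ such that, for small $\epsilon$, we have $\Theta_m(Y_m)\subset A_m$ for all $m\le m_0$, and $\Theta_{m_0}(Y_{m_0})\subset A_{m_0-1}$.

\medskip
\noindent\textbf{Step 2:} For $m\le m_0$ and small $\epsilon$, if $\Theta_{m*}z_m$ vanishes in $H_*(A_m,A_{m-1})$, then it vanishes in $H_*(A_{m-1}\cup\cN_m,A_{m-1})$. Here $\cN_m$ is a fixed open set of functions $g$ for which $g^q\ud x$ is close to $SP^m$.

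\medskip
\noindent\textbf{Step 3:} For small $\epsilon$, $\Theta_{m*}z_m\ne0$ in $H_*(A_m,A_{m-1})$ for all $m\le m_0$.

\medskip
Steps 1 and 3 contradict each other for $m=m_0$, which proves the theorem.

\subsection{Proof of Step 1}
\begin{lemma}\label{interaction}
There are constants $c,C>0$, independent of $m$, such that for small $\epsilon$
\begin{equation}\label{key}
Q(\Theta_m(x,t))\ge(1-C\epsilon^\gamma)\sum_{i=1}^mt_i^{1+2/N}+c\,\epsilon^\gamma\qquad\text{on }Y_m .
\end{equation}
\end{lemma}

\begin{proof}
Put $g=\Theta_m(x,t)$, $B_i=B_\varrho(x_i)$, $g_i=t_i^{1/q}g_{x_i,\epsilon}$ and $\phi_i=S_{B_i}(g_i^{1/k})$. Then $g^q=\sum g_i^q$. By \eqref{onebubble} and homogeneity,
\[
e:=\sum_i\int g_i\phi_i\ge\kappa^{-2/N}(1-C\epsilon^\gamma)\sum_it_i^{1+2/N}.
\]
Let $v=S(g^{1/k})$. By Lemma~\ref{lower}, $v\ge2M$ on $K$, where $M=c(\int g)^{1/k}$. So $w=v-M$ is positive on $K$ and belongs to $\cP_{B_i}(g^{1/k})$ for each $i$. Applying Lemma~\ref{picone} in each $B_i$ and summing, we obtain
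\[
\int_Kg\,w^{-k}\phi^{k+1}\le e,\qquad\text{where }\phi=\Big(\sum_i\phi_i^{k+1}\Big)^{\frac1{k+1}}.
\]
Since $p>k+1$, we have pointwise $\sum g_i\phi_i\le g(\sum\phi_i^p)^{1/p}\le g\phi$. H\"older's inequality now gives
\[
e\le\int_Kg\phi\le e^{\frac1{k+1}}\Big(\int_Kgw\Big)^{\frac k{k+1}},
\]
so that $\int_Kgw\ge e$. Therefore
\[
E(g)\ge\int gv\ge e+c\Big(\int g\Big)^{\frac{k+1}k}.
\]
By the concavity of $s\mapsto s^{1/q}$ and \eqref{onebubble}, $\int g\ge\sum t_i\int g_{x_i,\epsilon}\ge c\,\epsilon^{N/p}$. Since $N(k+1)/(pk)=\gamma$, this proves \eqref{key}.
\end{proof}

We have $\sum t_i^{1+2/N}\ge b_m$, with equality only for equal weights. Hence
\[
Q\circ\Theta_m\ge b_m+(c-Cb_m)\epsilon^\gamma .
\]
Choosing $m_0\ge2$ with $Cb_{m_0}<c$ proves Step 1. Since a zero weight does not affect $\Theta_m$, we also have $\Theta_m(Y'_m)\subset A_{m-1}$, and $\Theta_m(Y''_m)\subset A_{m-2}$ when $m\ge2$.

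\subsection{Proof of Step 2}
The space $SP^m$ is a compact polyhedron, hence an absolute neighborhood retract. So there are $\rho_m>0$ and a retraction $R_m$ of its open $\rho_m$-neighborhood, in the space of probability measures, onto $SP^m$. Put
\[
\cN_m=\{g\in X\;|\;\mathbf d(g^q\ud x,SP^m)<\rho_m\}.
\]
We prove two claims.

\smallskip
\emph{Claim A. If $\mathcal C\subset A_m$ is compact, then $T^j\mathcal C\subset A_{m-1}\cup\cN_m$ for large $j$.}

Otherwise there are $g_j\in\mathcal C$, along a sequence $j\to\infty$, with $Q(T^jg_j)\le b_m$ and $T^jg_j\notin\cN_m$. By \eqref{ascent}, $\delta(T^ig_j)\le C/j$ for some $i=i(j)<j$. The values $Q(T^ig_j)$ lie in $[\min_{\mathcal C}Q,b_m]\subset(b_{m+1},b_m]$. By Lemma~\ref{levels}, they tend to $b_m$. Then $Q(T^{j-1}g_j)\to b_m$ by monotonicity, and $\delta(T^{j-1}g_j)\to0$ by \eqref{ascent}. Lemma~\ref{levels} and \eqref{uc} give $T^jg_j\in\cN_m$ for large $j$, a contradiction.

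\smallskip
\emph{Claim B. For small $\epsilon$, $T_sT^j\Theta_m(Y_m)\subset A_{m-1}\cup\cN_m$ for all $j\ge0$ and $s\in[0,1]$.}

Otherwise, along a sequence $\epsilon\to0$, there are $s$ and $g=T^j\Theta_m(x,t)$ with $Q(T_sg)\le b_m$ and $T_sg\notin\cN_m$. By \eqref{ascent} and \eqref{key},
\[
b_m\ge Q(T_sg)\ge Q(g)\ge Q(\Theta_m(x,t))\ge\sum_it_i^{1+2/N}-o(1)\ge b_m-o(1).
\]
Thus $s\delta(g)\to0$, and $\|T_sg-g\|_q\to0$ by \eqref{uc}. If $j=0$ along a subsequence, then all $t_i\to1/m$, and so $\mathbf d(g^q\ud x,SP^m)\to0$. If $j\ge1$, write $g=Tg'$. Then $Q(g')\to b_m$ and $\delta(g')\to0$, so Lemma~\ref{levels} and \eqref{uc} give the same conclusion. In both cases $T_sg\in\cN_m$ for small $\epsilon$, a contradiction.

\smallskip
Suppose now that a class $\zeta\in H_*(Y_m,Y'_m)$ satisfies $\Theta_{m*}\zeta=0$ in $H_*(A_m,A_{m-1})$. Then $\Theta_{m*}\zeta$ already vanishes in $H_*(\mathcal C,\mathcal C\cap A_{m-1})$ for some compact $\mathcal C$ with $\Theta_m(Y_m)\subset\mathcal C\subset A_m$. By \eqref{ascent}, every $T_s$ preserves $A_{m-1}$. Claim A gives $(T^j\Theta_m)_*\zeta=0$ in $H_*(A_{m-1}\cup\cN_m,A_{m-1})$ for large $j$. By Claim B, $T^j\Theta_m$ and $\Theta_m$ are homotopic as maps of $(Y_m,Y'_m)$ into this pair. This proves Step 2 for every class $\zeta$.

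\subsection{Proof of Step 3}
We first define $z_m$. Triangulate $V^m\times\Delta_m$ so that the action of $\mathfrak S_m$ is regular and the quotient is a simplicial complex \cite[Chapter III]{Bre}. The product $z\times\dots\times z\times[\Delta_m]$ is represented by a unique relative simplicial cycle $\tilde z_m$, because it has top dimension. A transposition multiplies $\tilde z_m$ by $(-1)^{d+1}$, which equals $1$ in $\Z_\ell$ by our choice of $d$ and $\ell$. So $\tilde z_m$ is invariant.

The fixed set of a nontrivial permutation has codimension at least $d+1\ge2$. Hence $\mathfrak S_m$ acts freely on the simplices of dimensions $n_m$ and $n_m-1$. Keep one simplex of $\tilde z_m$ from each orbit, with its coefficient, and project to $Y_m$. The result is a relative cycle, and $z_m\in H_{n_m}(Y_m,Y_m')$ is its class. Note that $Y_1=V$ and $z_1=z$.

For $m\ge2$, let $\iota:V\times Y_{m-1}\to Y'_m$ be the map that adds a point with weight zero. It maps $V\times(Y_{m-1}\setminus Y'_{m-1})$ homeomorphically onto $Y'_m\setminus Y''_m$. The part of $\partial\tilde z_m$ on the face $\{t_1=0\}$ is $\pm z\times\tilde z_{m-1}$. Classes of top dimension are determined by their local coefficients at generic points. Therefore
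\begin{equation}\label{bdry}
\partial z_m=\pm\iota_*(z\times z_{m-1})\quad\text{in }H_{n_m-1}(Y'_m,Y''_m).
\end{equation}

Next we define a cohomology class. Realize the Eilenberg--MacLane space $K(\Z_\ell,d)$ as a topological abelian group, and represent $\alpha$ by a map $\bar\alpha:\overline\Omega\to K(\Z_\ell,d)$. The map $\frac1m\sum\delta_{x_i}\mapsto\sum\bar\alpha(x_i)$ defines a class $\alpha_m\in H^d(SP^m)$. Let $\pi:Y_m\to SP^m$ be given by $\pi(x,t)=\frac1m\sum\delta_{x_i}$, and put $\eta_m=\pi^*\alpha_m$. Addition of maps corresponds to addition of classes, so
\[
\iota^*\eta_m=\alpha\times1+1\times\eta_{m-1}.
\]
With \eqref{bdry}, this gives
\[
\partial(\eta_m\frown z_m)=\pm\iota_*\big((\alpha\frown z)\times z_{m-1}\big)\pm\iota_*\big(z\times(\eta_{m-1}\frown z_{m-1})\big).
\]
The map $\Theta_m\circ\iota$ is the projection onto $Y_{m-1}$ followed by $\Theta_{m-1}$. This projection sends $(\alpha\frown z)\times z_{m-1}$ to $z_{m-1}$, because $\langle\alpha,z\rangle=1$. It sends the second product to zero, because $d\ge1$. Hence
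\begin{equation}\label{cap}
\Theta_{m*}\,\partial(\eta_m\frown z_m)=\pm\Theta_{m-1*}z_{m-1}\quad\text{in }H_*(A_{m-1},A_{m-2}).
\end{equation}

Let $\xi\in H^d(\cN_m)$ be the pullback of $\alpha_m$ by $g\mapsto R_m(g^q\ud x)$. Let $Y_m^\circ$ be the open set where $\max_i|t_i-1/m|<\tau$. If $\tau$ and $\epsilon$ are small, then on $Y^\circ_m$ the segment joining $\Theta_m(x,t)^q\ud x$ to $\pi(x,t)$ stays within distance less than $\rho_m$ of $\pi(x,t)$. Therefore
\[
\Theta_m(Y^\circ_m)\subset\cN_m,\qquad\Theta_m^*\xi=\eta_m\ \text{ on }Y^\circ_m .
\]
We fix such a $\tau$. By \eqref{key}, $\Theta_m(Y_m\setminus Y_m^\circ)\subset A_{m-1}$ once $\epsilon$ is small. We now fix $\epsilon$ so that all the preceding statements hold for every $m\le m_0$.

Both $\cN_m$ and $A_{m-1}$ are open, so excision gives
\[
H_*(A_{m-1}\cup\cN_m,A_{m-1})\cong H_*(\cN_m,\cN_m\cap A_{m-1}).
\]
Thus the cap product with $\xi$ is defined on this group. Likewise $Y_m^\circ$ and $\Theta_m^{-1}(A_{m-1})$ form an open cover of $Y_m$. By naturality,
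\begin{equation}\label{nat}
\Theta_{m*}(\eta_m\frown z_m)=\xi\frown\Theta_{m*}z_m\quad\text{in }H_*(A_{m-1}\cup\cN_m,A_{m-1}).
\end{equation}

Suppose that $\Theta_{m*}z_m=0$ in $H_*(A_m,A_{m-1})$ for some $m\le m_0$, and take the least such $m$. By Step 2, both sides of \eqref{nat} vanish. If $m=1$, this is impossible, because the left-hand side is a class in $H_0(\cN_1)$ with augmentation $\langle\alpha,z\rangle=1$. If $m\ge2$, apply the boundary map of the triple $(A_{m-1}\cup\cN_m,A_{m-1},A_{m-2})$. By \eqref{cap}, we get $\Theta_{m-1*}z_{m-1}=0$ in $H_*(A_{m-1},A_{m-2})$, contrary to the choice of $m$. This proves Step 3 and completes the proof of Theorem~\ref{thm1}.\qed

\begin{thebibliography}{99}

\bibitem{AK} F. Abedin, J. Kitagawa, \emph{Inverse iteration for the Monge--Amp\`ere eigenvalue problem}, Proc. Amer. Math. Soc. 148 (2020), 4875--4886.

\bibitem{BC} A. Bahri, J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988), 253--294.

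\bibitem{Bre} G.E. Bredon, \emph{Introduction to Compact Transformation Groups}, Academic Press, 1972.

\bibitem{BK} H. Brezis, T. Kato, \emph{Remarks on the Schr\"odinger operator with singular complex potentials}, J. Math. Pures Appl. 58 (1979), 137--151.

\bibitem{BL} H. Brezis, E. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}, Proc. Amer. Math. Soc. 88 (1983), 486--490.

\bibitem{BN} H. Brezis, L. Nirenberg, \emph{Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents}, Comm. Pure Appl. Math. 36 (1983), 437--477.

\bibitem{CC} L. Caffarelli, X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., 1995.

\bibitem{CNS} L. Caffarelli, L. Nirenberg, J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. 155 (1985), 261--301.

\bibitem{CLO} W. Chen, C. Li, B. Ou, \emph{Classification of solutions for an integral equation}, Comm. Pure Appl. Math. 59 (2006), 330--343.

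\bibitem{CGY} K.-S. Chou, D. Geng, S. Yan, \emph{Critical dimension of a Hessian equation involving critical exponent and a related asymptotic result}, J. Differential Equations 129 (1996), 79--110.

\bibitem{CW} K.-S. Chou, X.-J. Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. 54 (2001), 1029--1064.

\bibitem{CFM} P. Cl\'ement, D.G. de Figueiredo, E. Mitidieri, \emph{Quasilinear elliptic equations with critical exponents}, Topol. Methods Nonlinear Anal. 7 (1996), 133--170.

\bibitem{DFGQ} W. Dai, J. Fu, C. Gui, G. Qin, \emph{Optimal rigidity results for the $k$-Hessian equation of Lane--Emden type}, arXiv:2608.04422.

\bibitem{dOU} J.F. de Oliveira, P. Ubilla, \emph{Extremal functions for a supercritical $k$-Hessian inequality of Sobolev-type}, arXiv:2004.02712.

\bibitem{DS} J.I. D\'iaz, J.E. Sa\'a, \emph{Existence et unicit\'e de solutions positives pour certaines \'equations elliptiques quasilin\'eaires}, C. R. Acad. Sci. Paris S\'er. I Math. 305 (1987), 521--524.

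\bibitem{dORU} J.M. do \'O, B. Ruf, P. Ubilla, \emph{On supercritical Sobolev type inequalities and related elliptic equations}, Calc. Var. Partial Differential Equations 55 (2016), Art. 83.

\bibitem{HK} R. He, W. Ke, \emph{On the Hessian Hardy--Sobolev inequality and related variational problems}, arXiv:2505.03245.

\bibitem{Hed} L.I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972), 505--510.

\bibitem{Lab} D. Labutin, \emph{Potential estimates for a class of fully nonlinear elliptic equations}, Duke Math. J. 111 (2002), 1--49.

\bibitem{Le} N.Q. Le, \emph{A spectral characterization and an approximation scheme for the Hessian eigenvalue}, arXiv:2012.07670.

\bibitem{MSS} C. Mercuri, B. Sciunzi, M. Squassina, \emph{On Coron's problem for the $p$-Laplacian}, arXiv:1402.3147.

\bibitem{MW} C. Mercuri, M. Willem, \emph{A global compactness result for the $p$-Laplacian involving critical nonlinearities}, Discrete Contin. Dyn. Syst. 28 (2010), 469--493.

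\bibitem{PV} N.C. Phuc, I.E. Verbitsky, \emph{Quasilinear and Hessian equations of Lane--Emden type}, Ann. of Math. 168 (2008), 859--914.

\bibitem{Struwe} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. 187 (1984), 511--517.

\bibitem{Tso} K. Tso, \emph{Remarks on critical exponents for Hessian operators}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990), 113--122.

\bibitem{Ver} I.E. Verbitsky, \emph{The Hessian Sobolev inequality and its extensions}, Discrete Contin. Dyn. Syst. 35 (2015), 6165--6179.

\bibitem{Wang} X.-J. Wang, \emph{A class of fully nonlinear elliptic equations and related functionals}, Indiana Univ. Math. J. 43 (1994), 25--54.

\end{thebibliography}
\end{document}
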